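\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\PP{\mathbb P}
\newcommand\KK{\mathcal K}
\newcommand\FF{\mathscr F}
\newcommand\GG{\mathscr G}
\newcommand\TT{\mathscr T}
\newcommand\OO{\mathscr O}
\newcommand\WW{\mathscr W}
\newcommand\QQ{\mathscr Q}
\newcommand\BB{\mathscr B}
\newcommand\eps{\varepsilon}
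\DeclareMathOperator\vol{vol}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\Der{Der}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Adj{Adj}
\DeclareMathOperator\dv{div}

\title{On the boundedness of foliated varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Alexeev proved that the volumes of stable surfaces satisfy the descending chain condition (DCC), and that stable surfaces of a given volume are bounded \cite{Ale94,HK16}. We prove analogues of both statements for foliations of any rank on complex projective varieties of any dimension. The foliations need not be algebraically integrable, and we use neither reduction of singularities nor a minimal model program for them.

Let $\FF$ be a foliation on a normal complex projective variety $X$. As in \cite{PS19,SS23}, we work with the adjoint divisors $K_X+sK_\FF$ for $s>0$. Such a divisor is \emph{canonical} if it is $\R$-Cartier and all its discrepancies are non-negative. Our boundedness theorem reads as follows.

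\begin{Theorem}\label{t-bdd}
Given $n\in\N$, a rational number $s>0$ and $v>0$, there is an integer $m>0$ with the following property. Let $X$ be a projective klt variety of dimension $n$ and $\FF$ a foliation on $X$ with $K_\FF$ $\Q$-Cartier. Assume that $K_X+sK_\FF$ is ample of volume $v$, and that $K_X+tK_\FF$ is canonical for all $t$ in some interval $[s,s+\eps]$, $\eps>0$. Then $m(K_X+sK_\FF)$ is a very ample Cartier divisor.
\end{Theorem}

Here $\eps$ may depend on $(X,\FF)$. The condition on discrepancies holds, for instance, whenever $X$ and $\FF$ have canonical singularities.

Behind Theorem~\ref{t-bdd} lies a statement with no hypothesis on singularities at all. Define the \emph{adjoint volume}
\[
\vol(X,\FF,s)=\inf_Y\vol(K_Y+sK_{\FF,Y}),
\]
where $Y$ runs over the smooth projective varieties birational to $X$ and $K_{\FF,Y}$ is the canonical divisor of the induced foliation. This is a birational invariant. It equals $\vol(K_X+sK_\FF)$ if that divisor is canonical.

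\begin{Theorem}\label{t-dcc}
Let $n\in\N$ and let $\Sigma\subset(0,\infty)$ be a DCC set. Then the numbers $\vol(X,\FF,s)$ with $\dim X=n$ and $s\in\Sigma$ form a DCC set. Thus the non-zero ones have a positive minimum.
\end{Theorem}

\begin{Corollary}\label{c-bir}
Let $\dim X=n$, $s\in\Sigma$ and $\vol(X,\FF,s)>0$. There is $m=m(n,\Sigma)$ such that $|pK_X+qK_\FF|$ is birational for all integers $p\ge m$ and $q\ge(p-1)s$. If also $\vol(X,\FF,s)\le v$, then $(X,\FF)$ is birational to a hypersurface in $\mathbb A^{n+1}$ with a foliation spanned by polynomial vector fields, all degrees being bounded in terms of $n$, $\Sigma$ and $v$.
\end{Corollary}

We give two applications. The first concerns the threshold
\[
\tau(\FF)=\inf\{s>0\mid\vol(X,\FF,s)>0\}.
\]

\begin{Theorem}\label{t-acc}
In each dimension $n$ the finite values of $\tau(\FF)$ satisfy the ascending chain condition. In particular there is $s_0=s_0(n)$ such that, if $\FF$ has canonical singularities and $K_\FF$ is big, then $\vol(X,\FF,s)>0$ for all $s\ge s_0$.
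\end{Theorem}

The second concerns $K_\FF$ itself. Hacon and Langer asked whether the volumes $\vol(K_\FF)$ of foliated surfaces of general type are well ordered \cite[Question~0.4]{HL21}. We show, in every dimension, that they are as long as $K_X$ is not much larger than $K_\FF$.

\begin{Theorem}\label{t-slope}
Fix $n\in\N$ and $c>0$. Consider the normal projective $n$-folds $X$ with $K_X$ $\Q$-Cartier and the foliations $\FF$ with canonical singularities and $K_\FF$ big, such that either $cK_\FF-K_X$ is pseudo-effective, or $K_\FF$ is nef and $K_X\cdot K_\FF^{n-1}\le cK_\FF^n$. Their volumes $\vol(K_\FF)$ form a DCC set.
\end{Theorem}

\begin{remark}
For $\FF=0$ these results go back to \cite{HM06,Tak06,Tsu06,HMX13}; we do not use them. Adjoint divisors on foliated surfaces were introduced by Pereira and Svaldi \cite{PS19}. For surfaces, boundedness, effective birationality and a lower bound for the volume were proved by Spicer and Svaldi \cite{SS23} when $s$ is large, and by Chen and Zhu \cite{CZ26} in general. These papers allow worse singularities than Theorem~\ref{t-bdd} and need only an upper bound on the volume. For algebraically integrable foliations in any dimension, see \cite{CLSS26} for the lower bound and \cite{HJLL,Fan25} for cases of the DCC for $\vol(K_\FF)$. By \cite{Lu25}, the term $K_X$ cannot be dropped from Corollary~\ref{c-bir}. We do not treat boundary divisors or positive characteristic, our constants are not effective, and we do not settle the question of Hacon and Langer without the bound $c$.

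The proof has three main ingredients. An averaging argument over iterated Nash blow-ups replaces reduction of singularities. An iteration of Wronskians along the leaves replaces invariance of plurigenera and weak positivity \cite{Vie83}; it is modelled on the induction of Siu and P\u aun \cite{Siu98,Pau07}. Finally, we pass to the generic point of a sequence of counterexamples, as \cite{HK16} does with ultraproducts, but in the Kolchin topology. The reduction to a birationally bounded family follows Tsuji's strategy as carried out in \cite{HMX13}. The fibrations we use are those attached to small Seshadri constants, as in \cite{EKL95,HwK03}.
\end{remark}

\section{Preliminaries}

\subsection{Definitions}
The induction passes to generic fibers of maps that have no relation to the foliation. We therefore need a relative notion.

\begin{defn}
Let $1\le d\le n$. A \emph{foliated field of type $(n,d)$} consists of fields $\C\subset k\subset\KK$ and a $\KK$-subspace $\FF\subset\TT:=\Der_\C(\KK)$ closed under the bracket. Here $k$ is algebraically closed of transcendence degree $n-d$ over $\C$, and $\KK$ is finitely generated of transcendence degree $d$ over $k$. The elements of $\FF$ need not annihilate $k$.
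\end{defn}

A \emph{model} is a smooth projective $k$-variety with function field $\KK$. A statement holds for \emph{high} models if it holds for all models dominating a fixed one. Divisors on different models are compared after pulling back to a common model. We write $A\preceq B$ if $B-A$ is pseudo-effective.

The spaces $H^0(Y,\Lambda)$ are regarded as subspaces of $\KK$. The \emph{moving part} of a finite-dimensional subspace $U\subset\KK$ is the divisor $-\min_{u\in U}\dv(u)$ on a high model, where it is generated by $U$. We call $U$ \emph{birational} if it defines a birational map. Standard facts on volumes, Seshadri constants and vanishing theorems are used as in \cite{Laz04}.

For a model $Y$ the sheaf $\Omega_{Y/\C}$ is locally free of rank $n$. Let $\GG\subset\TT$ be closed under the bracket, with basis $\xi_1,\dots,\xi_r$, and put $\GG_Y=\GG\cap\Der_\C(\OO_Y)$. We let $-K_{\GG,Y}$ be the divisor of the rational section $\xi_1\wedge\dots\wedge\xi_r$ of $\det\GG_Y$. Then $K_Y:=K_{\TT,Y}$ is a canonical divisor of $Y$ over $k$. Fix bases of $\TT$ and $\FF$, and put
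\[
D_Y(s)=K_Y+sK_{\FF,Y},\qquad \vol(s)=\inf_Y\vol(D_Y(s)),\qquad
R(p,q)=\bigcap_YH^0(Y,pK_Y+qK_{\FF,Y}).
\]
These divisors are compatible with push-forward. So the spaces in the intersection decrease, and they equal $R(p,q)$ for high $Y$.

A foliated field is \emph{pseudo-effective} if every $K_{\FF,Y}$ is. In that case $K_Y\preceq D_Y(s)\preceq D_Y(s')$ for $s\le s'$.

\begin{lemma}\label{l-psef}
If $d=n$ and $\vol(s)>0$ for some $s>0$, then the foliated field is pseudo-effective.
\end{lemma}

\begin{proof}
Otherwise $\FF_Y$ has positive degree on a movable curve class, for some $Y$ \cite{BDPP13}. Its maximal destabilizing subsheaf is then a foliation of positive minimal slope. By \cite[Theorem~1.1]{CP19}, such a foliation has algebraic leaves with rationally connected closures. On a high model $Y$ these are the general fibers $V$ of a morphism $Y\to T$. As $\FF$ contains the relative tangent bundle and is closed under the bracket, it is pulled back from $T$. Hence $D_Y(s)|_V\sim_\R(1+s)K_V$, which is not pseudo-effective. This contradicts the bigness of $D_Y(s)$.
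\end{proof}

\subsection{Nash divisors}
Let $\xi_1,\dots,\xi_r$ be the basis of $\FF$. Let $I_Y\subset\KK$ be the $\OO_Y$-module generated by the determinants $\det(\xi_it_j)$, where $t_1,\dots,t_r$ are local sections of $\OO_Y$. It is the image of $\bigwedge^r\Omega_{Y/\C}$, and it is contained in $\OO_Y(K_{\FF,Y})$, with equality in codimension one.

A \emph{Nash pair} $(Z,E)$ is a model $Z$ dominating a model $Y$ such that $I_Y\OO_Z=\OO_Z(E)$. We call $K_Z+sE$ a \emph{Nash divisor}. Since $I_Y\OO_{Y'}\subset I_{Y'}$, Nash divisors increase when $Y$ and $Z$ are replaced by higher models. Moreover $K_Z+sE\le D_{Y'}(s)$ for every $Y'$ dominating $Z$.

\begin{lemma}\label{l-avg}
Let $Y_0$ be a model. For $j\ge0$ choose $Y_{j+1}\to Y_j$ with $I_{Y_j}\OO_{Y_{j+1}}=\OO(E_j)$, and put $N_j=K_{Y_{j+1}}+sE_j$. For $J\ge1$ and $\eta=s/J$ we have
\[
\frac1J\sum_{j=1}^JD_{Y_{j+1}}(s)\le(1+\eta)N_J-\eta N_0 .
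\]
\end{lemma}

\begin{proof}
At the generic point of a prime divisor of $Y_{j+1}$, the cokernel of $\Omega_{Y_j/\C}\otimes\OO\to\Omega_{Y_{j+1}/\C}$ has length equal to the coefficient of $K_{Y_{j+1}}-K_{Y_j}$. By the theory of elementary divisors, the cokernel on $r$-th exterior powers is killed by this power of a uniformizer. Hence $K_{\FF,Y_{j+1}}-E_j\le K_{Y_{j+1}}-K_{Y_j}$, and so
\[
D_{Y_{j+1}}(s)\le N_J+s(K_{Y_{j+1}}-K_{Y_j})\qquad(j\le J).
\]
Sum over $j$ and use $K_{Y_{J+1}}-K_{Y_1}\le N_J-N_0$.
\end{proof}

We write $\eps(P)$ for the Seshadri constant of a nef divisor $P$ at a very general point. If $P$ is the moving part of a space that separates $j$-jets at a general point, then $\eps(P)\ge j$. Conversely, if $P$ is a nef and big $\Q$-divisor with $\eps(P)>t$, then $|mP|$ separates $mt$-jets at a general point for sufficiently divisible $m$ (with $t$ rational).

\begin{proposition}\label{p-nash}\leavevmode
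\begin{enumerate}
\item We have $\vol(s)=\sup\vol(K_Z+sE)$, the supremum being over all Nash pairs. In particular $\vol(s)$ is continuous in $s>0$.
\item Suppose that the foliated field is pseudo-effective, that $R(p,q)$ is birational and that $q\le ps$. Then there are a rational $s'\le s$, a Nash pair $(Z,E)$ and an ample $\Q$-divisor $P\le K_Z+s'E$ on $Z$ with $\eps(P)\ge1/2p$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The supremum is at most $v=\vol(s)$, so assume $v>0$. In Lemma~\ref{l-avg}, choose an ample $A$ on $Y_1$ with $A+N_0$ ample. By log-concavity, $(1+\eta)N_J+\eta A$ has volume at least $v$. Fujita approximation gives a nef $P\preceq(1+\eta)N_J+\eta A$ with $P^d\ge v-\eta$. For $\eta\le1$, pushing forward to $Y_1$ gives
\[
P^{d-1}\cdot A\le(P+A)^d\le c:=2^d\vol(D_{Y_1}(s)+A).
\]
By Siu's inequality, $(1+\eta)^d\vol(N_J)\ge\vol(P-\eta A)\ge v-\eta-dc\eta$. Now let $J\to\infty$. Thus $\vol(s)$ is both an infimum and a supremum of continuous functions of $s$, so it is continuous.

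(2) Let $H$ be the moving part of $R(p,q)$, and take $Y_0$ high. Then $H/p\preceq D_{Y_j}(s)$ for all $j$, so $H/p+\eta N_0\preceq(1+\eta)N_J$. As $H$ is big, $N_J-H/2p$ is big for large $J$. It stays big when $s$ is replaced by a nearby rational $s'\le s$. Write it as $A+\Delta$ with $A$ ample and $\Delta\ge0$, and take $P=H/2p+A$.
\end{proof}

Let $k\subset\KK_1\subsetneq\KK$ be a subfield that is algebraically closed in $\KK$. Let $k'$ be its algebraic closure and $\KK'=\KK\otimes_{\KK_1}k'$. Derivations extend uniquely to $\KK'$, so $\KK'/k'$ is again a foliated field. We call it the \emph{fiber} over $\KK_1$.

\begin{lemma}\label{l-fiber}
If a foliated field is pseudo-effective with $\vol(s)>0$, then so are its fibers.
\end{lemma}

\begin{proof}
Let $T$ be a model of $\KK_1$. For high $Y$, the geometric generic fiber $Y_{k'}$ of $Y\to T$ is a model of $\KK'/k'$. The sheaf $\Omega_{Y_{k'}/\C}$ is the pull-back of $\Omega_{Y/\C}$, so $K_Y$, $K_{\FF,Y}$ and $I_Y$ restrict to the corresponding objects on $Y_{k'}$.

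The models $Y_{k'}$ are cofinal. Indeed, the product of the Galois conjugates of an ideal on $Y_{k'}$ comes from an ideal on $Y$, which we can principalize. Hence the fiber is pseudo-effective. A big Nash divisor restricts to a big Nash divisor, and Proposition~\ref{p-nash}(1) gives the rest.
\end{proof}

\subsection{Wronskians}
Let $\GG\subset\TT$ be closed under the bracket, with basis $\xi_1,\dots,\xi_r$. For $j\ge1$ put
\[
N=\binom{j+r}r,\qquad N'=\binom{j+r}{r+1}=\frac{jN}{r+1},\qquad
W^j_\GG(u_1,\dots,u_N)=\det(\xi^\alpha u_i)_{|\alpha|\le j,\ i\le N},
\]
where $\xi^\alpha=\xi_1^{\alpha_1}\cdots\xi_r^{\alpha_r}$. Write $J_\GG(a_0,\dots,a_r)=a_0^{r+1}\det\big(\xi_i(a_l/a_0)\big)=\pm W^1_\GG(a_0,\dots,a_r)$.

\begin{lemma}\label{l-wr}\leavevmode
\begin{enumerate}
\item If $u_i\in H^0(Y,L)$, then $W^j_\GG(u_1,\dots,u_N)\in H^0(Y,NL+N'K_{\GG,Y})$.
\item If $J_\GG(a)\ne0$, the Wronskian $W^j_\GG$ of the $N$ functions $ga^\alpha$, $|\alpha|=j$, is a non-zero integer multiple of $g^NJ_\GG(a)^{N'}$.
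\end{enumerate}
\end{lemma}

\begin{proof}
By the Leibniz rule, multiplying all the $u_i$ by $g$ multiplies $W^j_\GG$ by $g^N$. Let $\xi=B\eta$ for another basis $\eta$. Since $\GG$ is closed under the bracket, the $\xi^\alpha$ are expressed in the $\eta^\alpha$ by a block triangular matrix with diagonal blocks $\Sym^iB$. So the two Wronskians differ by the factor $(\det B)^{N'}$.

For (1), let $\eta$ be a basis of $\GG_Y$ at the generic point of a prime divisor. For (2), let $\eta$ be dual to the functions $t_l=a_l/a_0$. Then the matrix $(\eta^\alpha t^\beta)$ is triangular with diagonal entries $\beta!$.
\end{proof}

\begin{defn}\label{d-wa}
A \emph{Wronskian algebra} is a family of $k$-subspaces $\WW_w\subset\KK$, $w\in\N^3$, such that
\begin{enumerate}
\item $\WW_w\WW_{w'}\subset\WW_{w+w'}$,
\item ratios of elements of $\WW_{(1,0,0)}$ generate $\KK$ over $k$, and
\item for all sufficiently divisible $j$ and all $w$, the Wronskians $W^j_\TT$ of elements of $\WW_w$ lie in $\WW_{Nw+(0,N',0)}$, and their Wronskians $W^j_\FF$ lie in $\WW_{Nw+(0,0,N')}$.
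\end{enumerate}
In (3), $N$ and $N'$ are computed with the rank of $\TT$ and of $\FF$ respectively.
\end{defn}

The next statement is our substitute for an extension theorem. It says that a Wronskian algebra contains almost all sections of every Nash divisor.

\begin{proposition}\label{p-flow}
Let $\WW$ be a Wronskian algebra and $(Z,E)$ a Nash pair. There are an ample divisor $L$ on $Z$ and an integer $l_0$ with the following property. If $s,t\ge0$ are rational and $P\le K_Z+sE$ is an ample $\Q$-divisor, then for all sufficiently divisible $m$
\[
H^0(Z,m(L+tP))\subset\WW_{m(l_0,t,st)}.
\]
\end{proposition}

\begin{proof}
Say that an ample $\Q$-divisor $\Lambda$ \emph{has weight} $w\in\Q^3$ if $H^0(m\Lambda)\subset\WW_{mw}$ for all sufficiently divisible $m$. High powers of a very ample subspace fill out the complete linear system. So it is enough that one $\WW_{mw}$ contain a very ample subspace of $H^0(m\Lambda)$. We record two consequences.
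\begin{itemize}
\item[(a)] An ample $\Lambda'\le\Lambda$ has every weight that $\Lambda$ has.
\item[(b)] If $\Lambda$ has weight $w$ and $\WW_{mw'}$ contains a base point free subspace of $H^0(m\Lambda')$, then $\theta\Lambda+\Lambda'$ is ample of weight $\theta w+w'$ for all rational $\theta>0$.
\end{itemize}

Let $A$ be very ample on $Z$. Let $B$ be very ample on the model $Y$ with $I_Y\OO_Z=\OO_Z(E)$. By Definition~\ref{d-wa}(2), there are $g\neq0$ and $l$ with $gH^0(A)\subset\WW_{(l,0,0)}$. So $A-\dv(g)$ has weight $(l,0,0)$. Let $L$ be a multiple of this divisor such that $L-A$ and $L-B$ are ample, and let $(l_0,0,0)$ be its weight.

Suppose that $\Lambda=L+tP$ has weight $w$, and let $j=m$ be sufficiently divisible. If $g\in H^0(m(\Lambda-B))$ and $a_0,\dots,a_r\in H^0(Y,B)$, then the functions $ga^\alpha$, $|\alpha|=m$, lie in $\WW_{mw}$. By Lemma~\ref{l-wr}(2),
\[
g^NJ_\FF(a)^{N'}\in\WW_{Nmw+(0,0,N')}.
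\]
The differentials of ratios of sections of $B$ generate $\Omega_{Y/\C}$. Hence the $J_\FF(a)$ generate $\OO_Z(E+(r+1)B)$. So the functions displayed above span a base point free subspace of $H^0\big(Nm(\Lambda+\frac1{r+1}E)\big)$. With $\TT$ and $A$ in place of $\FF$ and $B$, we get in the same way a base point free system for $\Lambda+\frac1{n+1}K_Z$.

Let $\tau\ge0$ be rational with $\tau(n+1)+\tau s(r+1)<1$. Taking a convex combination of these two divisors and $\Lambda$, we see from (b) that $\Lambda+\tau(K_Z+sE)$ is ample of weight $w+\tau(0,1,s)$. By (a), $\Lambda+\tau P$ has the same weight. The bound on $\tau$ does not depend on $t$, so the proposition follows by iteration from $t=0$.
\end{proof}

\subsection{Seshadri constants and birationality}
Fix $s_{\min}>0$. Consider a pseudo-effective foliated field and $s\ge s_{\min}$ with $\vol(s)>0$, and abbreviate $D_Y=D_Y(s)$.

Call a pair of integers $(p,q)$ \emph{admissible} if $p\ge1$ and $(p-1)s\le q\le ps$. Put $c_0=2+1/s_{\min}$. For every $\lambda\ge0$ there is an admissible pair with $\lambda+1<p\le\lambda+c_0$: let $q$ be the least integer exceeding $(\lambda+1)s$, and $p=\lceil q/s\rceil$. If $(p,q)$ is admissible and $R(p,q)$ is birational, then its moving part $H$ satisfies
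\begin{equation}\label{e-mov}
\eps(H)\ge1\qquad\text{and}\qquad H\preceq pD_Y\ \text{ for high }Y.
\end{equation}
Let $\ell$ be the least $p$ that occurs in such a pair. It is finite by Proposition~\ref{p-nash}(1) and the following lemma.

\begin{lemma}\label{l-crit}
Let $\lambda\ge0$. Suppose that for every high $Y$ there is a nef $\Q$-divisor $P$, on some model, with $\eps(P)>2d$ and $P\preceq\lambda D_Y$. Then $R(p,q)$ is birational whenever $p>\lambda+1$ and $q\ge(p-1)s$. In particular $\ell\le\lambda+c_0$.
\end{lemma}

\begin{proof}
Put $L=(p-1)K_Y+qK_{\FF,Y}$. Then $L-P$ is big. On the blow-up of two very general points, $P$ minus $d$ times the exceptional divisor is nef. So $|K_Y+L|$ separates the two points by Kawamata--Viehweg vanishing. This holds for all high $Y$.
\end{proof}

\section{The proofs of the main results}

\subsection{Preliminary results}
The first three lemmas deal with fibrations whose fibers have small degree.

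\begin{lemma}\label{l-fib}
Let $H$ be a nef and big Cartier divisor on a model. There are subfields $\KK(t)\supset k$, $t\ge1$, algebraically closed in $\KK$ and decreasing in $t$, with the following properties. Let $f:Y\to T$ be a morphism from a high model to a model of $\KK(t)$, with general fiber $V$. Then
\begin{enumerate}
\item $f$ contracts every curve $C$ through a very general point $x$ with $H\cdot C\le t\mult_xC$;
\item $H^{\dim V}\cdot V\le(2^dt)^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{$t$-family} is a flat family of integral curves $C_u\subset Y$, over a smooth affine variety $S$, with marked points $x_u\in C_u$. We require that $u\mapsto x_u$ be dominant and that $H\cdot C_u\le t\mult_{x_u}C_u$. Let $\KK(t)$ consist of the functions that are constant on the general member of every $t$-family. Pointed curves on $Y$ form countably many families, and stratifying these gives (1).

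Make the same construction on the geometric generic fiber of $f$. The resulting field is Galois invariant, so it descends to a field between $\KK(t)$ and $\KK$. Every $t$-family on $Y$ induces $t$-families on the fiber, so this field is $\KK(t)$. It therefore suffices to show that $\KK(t)=k$ implies $H^d\le(2^dt)^d$.

For $x\in Y$ and $\tau>0$ consider the closed set
\[
B_x(\tau)=\{z\in Y\mid \mult_z\Delta\ge\mult_x\Delta-\tau\ \text{ for all effective }\Delta\sim_\Q H\}.
\]
If $z\in B_x(\tau)$, then $B_z(\tau)\subset B_x(2\tau)$. These sets are cut out by countably many algebraic conditions. So for very general $x$, $B_x(\tau)$ is the fiber of a fixed closed subset of $Y\times Y$.

We claim that $C_u\subset B_{x_u}(t)$ for a very general member of a $t$-family. Over a dense open subset of $S$, the sections of $mH$ vanishing to order at least $a$ at $x_u$ form a vector bundle. Take a local section of it, and let $\mu$ be its multiplicity along the universal curve. The differentiation lemma \cite[Proposition~2.3]{EKL95} gives a family of divisors in $|mH|$ whose general member has multiplicity at least $a-\mu$ at $x_u$ and does not contain $C_u$. Intersecting with $C_u$ gives $a-\mu\le mt$, which is the claim.

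Suppose that $B_x(2^dt)\ne Y$ for very general $x$. Then for some $\tau\in\{t,2t,\dots,2^{d-1}t\}$ the sets $B_x(\tau)$ and $B_x(2\tau)$ have the same dimension $d'<d$ at $x$. Let $Z\ni x$ be a $d'$-dimensional component of $B_x(\tau)$; it is also a component of $B_x(2\tau)$. A very general point $z$ of $Z$ is very general in $Y$, and near $z$ we have $B_z(\tau)\subset B_x(2\tau)=Z$. So $Z$ is the only component of $B_z(\tau)$ through $z$.

Thus $B_x(\tau)$ has a unique component $Z_x$ through a very general $x$. The rational map $x\mapsto[Z_x]$ to the Chow variety is non-constant, and it is constant on $Z_x$. By the claim it is constant on the general member of every $t$-family. This contradicts $\KK(t)=k$.

Hence $B_x(2^dt)=Y$, that is, $\mult_x\Delta\le2^dt$ for all $\Delta$. Counting sections gives $H^d\le(2^dt)^d$.
\end{proof}

\begin{lemma}\label{l-base}
For $e\ge1$ there is $c(e)$, depending only on $d$ and $e$, with the following property. Let $H$ be the moving part of a birational space $U$. Let $f:Y\to T$ have connected fibers, with $0<\dim T<d$, and let the general fiber have $H$-degree at most $e$. Let $b\ge c(e)$, and assume that $H\cdot C>b\mult_xC$ for every curve $C$ through a very general point $x$ that is not contracted by $f$. Then, after replacing $T$ and $Y$ by higher models, there is a nef and big divisor $G$ on $T$ with
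\[
\eps(G)\ge b\qquad\text{and}\qquad f^*G\preceq a_1H+a_2K_Y,\quad 0\le a_1,a_2\le c(e).
\]
\end{lemma}

\begin{proof}
Let $V$ be a general fiber and $d'=\dim V$. We may assume that $H^{d'}\cdot V=e$. The images of $\Sym^eU$ in the spaces $H^0(V,eH)$ have dimension $\rho\le e^d+d$. After blowing up $T$, they extend to a locally free quotient $\QQ$ of $\Sym^eU\otimes\OO_T$. Put $G=\det\QQ$.

Let $\Gamma\subset T$ be a curve through a very general point $y$. Let $S$ be the component of $f^{-1}(\Gamma)$ that dominates $\Gamma$, and $h=H^{d'+1}\cdot S$. Take $d'+2$ general elements of $U$. They have no common zero on $S$, and they map $S$ birationally onto a hypersurface of bidegree $(h,e)$ in $\Gamma^\nu\times\PP^{d'+1}$, where $\Gamma^\nu$ is the normalization. Its equation is a line subbundle of degree $-h$, and this subbundle is the kernel of
\[
\Sym^e(k^{d'+2})\otimes\OO_{\Gamma^\nu}\to\QQ|_{\Gamma^\nu}.
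\]
So the image has degree $h$. The cokernel is globally generated, whence $G\cdot\Gamma\ge h$.

Now cut $S$ by $d'$ general members of $U$ through a very general point $x\in f^{-1}(y)$. The resulting $1$-cycle has multiplicity at least $\mult_xS=\mult_y\Gamma$ at $x$. None of its components through $x$ is contracted by $f$. Hence $h\ge b\mult_y\Gamma$. This shows that $\eps(G)\ge b$, and so $G$ is big.

Apply Lemma~\ref{l-wr}(1) to $\Der_k(k(T))$. If $|mG|$ separates $j$-jets at a general point, then $mG+\frac j{\dim T+1}K_T$ is $\Q$-effective. Therefore
\begin{equation}\label{e-KT}
-K_T\preceq(d/b)\,G .
\end{equation}

Choose $d'-1$ general pencils in $|(e+1)H|$. Let $\GG$ be the rank one foliation annihilating $k(T)$ and the functions that define the pencils. Wedging their differentials with a top form on $T$ gives a section of the determinant of the conormal sheaf. Hence
\[
K_{\GG,Y}\preceq K_Y-f^*K_T+2d(e+1)H.
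\]
A general leaf of $\GG$ is a complete intersection in $V$ of members of $|(e+1)H|$. Restriction of $H^0(V,eH)$ to it is injective, since $-H$ has no sections at any stage.

The Wronskian $W^{\rho-1}_\GG$ is $k(T)$-multilinear. So for $u_i\in\Sym^eU$ it is the product of the section $u_1\wedge\dots\wedge u_\rho$ of $G$ with a fixed rational function. This function is non-zero by the injectivity just noted. The sections $u_1\wedge\dots\wedge u_\rho$ have no common zero, so Lemma~\ref{l-wr}(1) gives
\[
f^*G\preceq\rho eH+\tbinom\rho2\big(K_Y-f^*K_T+2d(e+1)H\big).
\]
If $b\ge2d\binom\rho2$, then by \eqref{e-KT} the term $-\binom\rho2f^*K_T$ is at most $\frac12f^*G$. Move it to the left.
\end{proof}

\begin{lemma}\label{l-wp}
Let the foliated field be pseudo-effective, and let $f:Y\to T$ have connected fibers, with $0<\dim T<d$. Suppose that the fiber over $k(T)$ is pseudo-effective and that its space $R(p,q)$ is birational, with $q\le ps$. Let $G$ be a nef and big $\Q$-divisor on $T$ with $\eps(G)>1$, let $A$ be very ample on $Y$, and let $\eta>0$. Then there is a nef $\Q$-divisor $P$, on some model, with $\eps(P)\ge1$ and
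\[
P\preceq 2pD_Y(s)+\big(2p(n+1)(1+s)+1\big)f^*G+\eta A .
\]
\end{lemma}

\begin{proof}
Let $\KK'/k'$ be the fiber. For $w\in\N^3$ put
\[
\Lambda_w=w_0A+w_1\big(K_Y+(n+1)f^*G\big)+w_2\big(K_{\FF,Y}+(r+1)f^*G\big),
\]
and let $\WW_w\subset\KK'$ be the $k'$-span of $H^0(Y,\Lambda_w)$. We check that $\WW$ is a Wronskian algebra on $\KK'/k'$. Only condition (3) is not clear.

For sufficiently divisible $j$, the space $H^0(T,jG)$ generates $j$-jets over $k$ at the generic point of $T$. It is stable under multiplication by $k$, so by Nakayama's lemma it also generates $j$-jets over $\C$. Thus for $c\in k'$ there are $\lambda_\mu\in k'$ and $g_\mu\in H^0(T,jG)$ such that $Qc=\sum\lambda_\mu Qg_\mu$ for every $\C$-linear differential operator $Q:k'\to\KK'$ of order at most $j$. By the Leibniz rule,
\[
\xi^\alpha(c\sigma)=\sum\lambda_\mu\,\xi^\alpha(g_\mu\sigma)\qquad(|\alpha|\le j,\ \sigma\in\KK).
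\]
So a Wronskian $W^j_\FF$ of elements of $\WW_w$ is a $k'$-linear combination of Wronskians of elements of $H^0(Y,\Lambda_w+jf^*G)$. As $Nj=(r+1)N'$, it lies in $\WW_{Nw+(0,0,N')}$ by Lemma~\ref{l-wr}(1). The same argument applies to $\TT$.

Apply Proposition~\ref{p-nash}(2) to the fiber, obtaining $s'\le s$, and then apply Proposition~\ref{p-flow} to $\WW$. For every integer $t>0$ and sufficiently divisible $m$, the space $H^0(Y,\Lambda_{m(l_0,t,s't)})$ separates $j$-jets along the fiber of $f$ at a general point, where $j=mt/2p$. Its product with $H^0(T,jG)$ then separates $j$-jets at a general point of $Y$. Let $jP$ be the moving part of this product. It satisfies the required inequality once $2pl_0/t\le\eta$.
\end{proof}

We turn to birationally bounded families. From now on we identify $k$ with the algebraic closure of $\C(y_1,\dots,y_{n-d})$.

Let the foliated field be pseudo-effective, let $(l,q)$ be admissible for $s\ge s_{\min}$, and let $R(l,q)$ be birational. Choose general $\sigma_0,\dots,\sigma_{d+1}\in R(l,q)$, and put $x_j=\sigma_j/\sigma_0$ for $1\le j\le d$ and $z=\sigma_{d+1}/\sigma_0$. Let $H$ be the moving part of $\sigma_0^{-1}R(l,q)$. Then $\KK=k(x)[z]/(\Phi)$, where $\Phi\in k[x,z]$ is monic in $z$, and its degree in $z$ and total degree both equal $H^d$.

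Let $u_1,\dots,u_n$ be the $x_j$ and $y_j$, and $\partial_1,\dots,\partial_n$ the dual basis of $\TT$. For a suitable ordering, $\FF$ has a basis
\[
\xi_a=\partial_a+\sum_{b>r}c_{ab}\partial_b\qquad(1\le a\le r).
\]
We use these bases of $\TT$ and $\FF$. Since $1,u_1,\dots,u_n\in H^0(Y,H)$, Lemma~\ref{l-wr}(1) with $j=1$ gives
\begin{equation}\label{e-eff}
K_Y+(n+1)H\ge0\qquad\text{and}\qquad 1,\,c_{ab}\in H^0(Y,K_{\FF,Y}+(r+1)H).
\end{equation}
The \emph{degree} of a rational function is the intersection of its polar divisor with $H^{d-1}$.

\begin{lemma}\label{l-pres}
If $l^d\vol(s)\le C$, then the degrees of $\Phi$ and of the $c_{ab}$ are bounded in terms of $n$, $C$ and $s_{\min}$. Any function of bounded degree has the form $g/(h\Phi_z)$, with $g\in k[x,z]$ and $h\in k[x]$ of bounded degree and $\Phi_z=\partial\Phi/\partial z$.
\end{lemma}

\begin{proof}
By \eqref{e-mov}, $H^d\le C$. By \eqref{e-eff}, $sK_{\FF,Y}\preceq D_Y+(n+1)H$. So the moving part $M$ of the span of $1$ and $c_{ab}$ satisfies $M+H\preceq c\,lD_Y$ for high $Y$, with $c=c(n,s_{\min})$. Hence $M\cdot H^{d-1}\le(M+H)^d\le c^dC$.

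The normalization $X^\nu$ of the projective hypersurface defined by $\Phi$ is finite over $\PP^d$. Given a function $\gamma$ of degree $\delta$, let $h$ be an equation of the push-forward of its polar divisor to $\PP^d$. Then $h\gamma\in H^0(X^\nu,\delta H)$. As $\Phi_z$ lies in the conductor, $\Phi_zh\gamma$ is a polynomial of degree at most $\delta+\deg\Phi-1$.
\end{proof}

Now take a sequence of foliated fields of type $(n,d)$, with data $s_i,l_i,q_i$ as above and $l_i^d\vol_i(s_i)$ bounded. After passing to a subsequence, we may assume that $r$, $\deg\Phi$ and the ordering of the $u_j$ are constant. Write $c_{ab}=g_{ab}/(h\Phi_z)$ with a common $h$. The coefficients of $\Phi$, $h$ and the $g_{ab}$ form a point $\mathbf a_i$ of a fixed affine space over $k$.

Let $\mathscr A$ be the ring of differential polynomials over $k$, for the derivations $\partial/\partial y_j$, in the coordinates of this space. By the Ritt--Raudenbush theorem \cite[Chapter~III]{Kol73}, radical differential ideals of $\mathscr A$ satisfy the ascending chain condition. So we can choose a subsequence whose vanishing ideal is maximal among those of all subsequences. After renumbering we have:
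\begin{equation}\label{e-gen}
\begin{gathered}
\text{an element of $\mathscr A$ that is non-zero at some $\mathbf a_i$}\\
\text{is non-zero at all but finitely many $\mathbf a_i$.}
\end{gathered}
\end{equation}

With the universal $\Phi$, $h$ and $g_{ab}$, form $\BB=\mathscr A[x,z]/(\Phi)\,[1/(h\Phi_z)]$. The formulas for the $\partial_j$ and the $\xi_a$ define derivations of $\BB$. Evaluation at $\mathbf a_i$ gives homomorphisms $\phi_i:\BB\to\KK_i$ that commute with them.

Let $\widetilde\WW_w\subset\BB$, $w\in\N^3$, be the smallest family of $k$-subspaces that satisfies conditions (1) and (3) of Definition~\ref{d-wa} for all $j$ and has $1,x_1,\dots,x_d,z\in\widetilde\WW_{(1,0,0)}$. Each $\phi_i(\widetilde\WW)$ is a Wronskian algebra. By Lemma~\ref{l-wr}(1), for high models $Y$ of $\KK_i$,
\begin{equation}\label{e-reg}
\phi_i(\widetilde\WW_w)\subset H^0(Y,w_0H_i+w_1K_Y+w_2K_{\FF_i,Y}).
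\end{equation}

\begin{proposition}\label{p-trans}
For this subsequence, let $s>0$ and $s_i'\ge\max(s,s_i)$, and assume that $l_i^d\vol_i(s'_i)$ is bounded. Then $\liminf\vol_i(s_i')\ge\vol_1(s)$.
\end{proposition}

\begin{proof}
We make two observations. First, if $b_1,\dots,b_\nu\in\BB$ have $k$-linearly independent images under $\phi_1$, then the same is true under almost all $\phi_i$. Indeed, after clearing denominators the $b_j$ lie in the free $\mathscr A$-module $\mathscr A[x,z]/(\Phi)$, and we apply \eqref{e-gen} to a minor.

Second, if $H$ is the moving part of a birational space and $\Lambda$ is a divisor, then
\begin{equation}\label{e-ok}
d!\,h^0(\Lambda)\le\vol(\Lambda+dH).
\end{equation}
To see this, take the lexicographic valuation at a general point, in local coordinates given by sections of $H$. The sections of $\Lambda$ have $h^0(\Lambda)$ distinct values $\nu$, and the Okounkov body of $\Lambda+dH$ contains all the cubes $\nu+[0,1]^d$. Its Euclidean volume is $\vol(\Lambda+dH)/d!$ by \cite[Theorem~A]{LM09}.

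Let $0<v<\vol_1(s)$. By Proposition~\ref{p-nash}(1) and Fujita approximation, there are a rational $s'\le s$, a Nash pair $(Z,E)$ for $\KK_1$ and an ample $P\le K_Z+s'E$ with $P^d>v$. Apply Proposition~\ref{p-flow} to $\phi_1(\widetilde\WW)$. For each integer $t>0$ we find $m\ge d$ with
\[
d!\dim\phi_1(\widetilde\WW_{m(l_0,t,s't)})\ge(mt)^dv.
\]
By the first observation this also holds for almost all $\phi_i$. For such $i$ and high $Y$, \eqref{e-reg}, \eqref{e-ok} and \eqref{e-mov} give
\[
(mt)^dv\le\vol\big((ml_0+d)H_i+mtD_Y(s')\big)\le\big((ml_0+d)l_i+mt\big)^d\vol(D_Y(s'_i)).
\]
Take the infimum over $Y$. Then
\[
v^{1/d}\le\vol_i(s_i')^{1/d}+\frac{l_0+1}t\,l_i\vol_i(s_i')^{1/d}
\]
for almost all $i$. Since $l_0$ does not depend on $t$, we conclude by letting $t\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{t-dcc}, Corollary~\ref{c-bir} and Theorem~\ref{t-acc}}
We prove the following relative statement by induction on $d$.

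\begin{theorem}\label{t-rel}
Fix $n$, $d$ and a DCC set $\Sigma\subset(0,\infty)$. Consider the pseudo-effective foliated fields of type $(n,d)$.
\begin{enumerate}
\item The numbers $\vol(s)$, $s\in\Sigma$, form a DCC set.
\item The integer $\ell$ is bounded for $s\in\Sigma$ with $\vol(s)>0$.
\item The finite thresholds $\inf\{s>0\mid\vol(s)>0\}$ satisfy the ascending chain condition. In particular they are bounded.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume the theorem for all smaller $d$ and all DCC sets. Let $s_0$ exceed all the finite thresholds in these smaller dimensions. Let $p_1$ bound $\ell$ in these dimensions for the set $\Sigma\cup\{s_0\}$. Take $s_{\min}=\min\Sigma$. Constants below depend only on $n$, $d$ and $\Sigma$.

\begin{claim}\label{c-dich}
There is a constant $C$ such that, whenever $s\in\Sigma$ and $\vol(s)>0$, either $\ell\le C$ or $\ell^d\vol(s)\le C$.
\end{claim}

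\begin{proof}
We may assume that $\ell>2c_0$. Let $H_0$ be the moving part of a birational $R(\ell,q_0)$, with $(\ell,q_0)$ admissible. Choose an admissible $(p,q)$ with
\[
(2d+1)\ell+1<p\le c_1\ell,\qquad c_1=2d+1+c_0.
\]
By Lemma~\ref{l-crit} applied to $(2d+1)H_0$, the space $R(p,q)$ is birational. Let $H$ be its moving part.

We first show that
\begin{equation}\label{e-deg}
H^d\ge\tfrac12\ell\vol(s)^{1/d}-d-1 .
\end{equation}
For high $Y$ choose a nef $\Q$-divisor $P\preceq\ell D_Y$ with $P^d\ge(\ell/2)^d\vol(s)$. Put
\[
L=(p-1)K_Y+qK_{\FF,Y}-(d-1)H_0 .
\]
Then $L-P$ is big. So on a higher model $Y'$ there is an integral divisor $L'\le L$ of the form $P+A+\Delta$, where $A$ is nef and big and $\Delta\ge0$ has simple normal crossings and $\lfloor\Delta\rfloor=0$.

Let $\Gamma$ be the intersection of $d-1$ general members of $|H_0|$. By repeated use of Kawamata--Viehweg vanishing, $H^0(K_{Y'}+L'+(d-1)H_0)$ surjects onto $H^0(\Gamma,K_\Gamma+L'|_\Gamma)$. Riemann--Roch and the Khovanskii--Teissier inequality now give
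\[
\dim R(p,q)\ge P\cdot H_0^{d-1}-1\ge\tfrac12\ell\vol(s)^{1/d}-1.
\]
Since $H^d\ge\dim R(p,q)-d$, this proves \eqref{e-deg}.

Next, $\eps(H)<t_0:=(4d+2)c_1$. Otherwise Lemma~\ref{l-crit} applied to $H/2c_1$ gives $\ell\le\ell/2+c_0$. Hence, in the notation of Lemma~\ref{l-fib}, $\KK(t_0)\ne\KK$.

We shall specify a function $b(e)\ge c(e)$ below. Put $e_i=(2^dt_i)^d$ and $t_{i+1}=\max(t_i,b(e_i))$. If $H^d\le e_d$, then $\ell^d\vol(s)$ is bounded by \eqref{e-deg}. So assume that $H^d>e_d$. Then $\KK(t_d)\ne k$ by Lemma~\ref{l-fib}(2).

The $d+1$ fields $\KK(t_0)\supset\dots\supset\KK(t_d)$ have transcendence degrees in $[1,d-1]$ over $k$. This is impossible for $d=1$, and in general two consecutive ones are equal, say $\KK(t_i)=\KK(t_{i+1})$. The corresponding fibration $f:Y\to T$ satisfies the hypotheses of Lemma~\ref{l-base} with $e=e_i$ and $b=b(e)$. We obtain $G$ with $\eps(G)\ge b$. As $H\preceq c_1\ell D_Y$ and $K_Y\preceq D_Y$, we have
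\[
f^*G\preceq 2c_1c(e)\,\ell D_Y\qquad\text{for all high }Y.
\]

Put $s'=\min(s,s_0)$. By Lemma~\ref{l-fiber} and the choice of $s_0$, the fiber over $k(T)$ is pseudo-effective and has $\vol(s')>0$. By the choice of $p_1$, it has a birational $R(p',q')$ with $p'\le p_1$ and $q'\le p's'$.

Apply Lemma~\ref{l-wp} with $s'$ and $2G/b$, taking $\eta$ so small that $\eta A\preceq D_Y$. For every high $Y$ we get a nef $P$ with $\eps(P)\ge1$ and
\[
P\preceq\Big(2p_1+1+\frac{c_2\,c(e)}{b}\,\ell\Big)D_Y,\qquad c_2=4c_1\big(2p_1(n+1)(1+s_0)+1\big).
\]
Take $b(e)=2(2d+1)c_2c(e)$. Lemma~\ref{l-crit} applied to $(2d+1)P$ gives
\[
\ell\le(2d+1)(2p_1+1)+\ell/2+c_0,
\]
so $\ell$ is bounded.
\end{proof}

(1) Suppose that $\vol_i(s_i)$ is strictly decreasing, with $s_i\in\Sigma$. We may assume that the $s_i$ are non-decreasing. By Claim~\ref{c-dich}, $\ell_i^d\vol_i(s_i)$ is bounded. Pass to a subsequence and apply Proposition~\ref{p-trans} with $s=s_1$ and $s_i'=s_i$. We get $\liminf\vol_i(s_i)\ge\vol_1(s_1)$, a contradiction.

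(2) By (1) the non-zero volumes are bounded from below. Now use Claim~\ref{c-dich}.

(3) Suppose that the thresholds $\tau_i>0$ are strictly increasing. The function $\vol_i$ is continuous and non-decreasing, so there are $s_i\in(\tau_i,\tau_{i+1})$ with $0<\vol_i(s_i)<1/i$. This contradicts (1) for the DCC set $\{s_i\}$.
\end{proof}

By Lemma~\ref{l-psef}, the case $d=n$ gives Theorem~\ref{t-dcc} and the first assertion of Theorem~\ref{t-acc}.

Suppose that $\FF$ has canonical singularities, and let $\pi:Y\to X$ be a resolution. Then $D_{Y'}(s)\ge K_Y+s\pi^*K_\FF$ for all $Y'$ dominating $Y$. Hence
\begin{equation}\label{e-lim}
\liminf_{s\to\infty}s^{-n}\vol(X,\FF,s)\ge\vol(K_\FF).
\end{equation}
So $\tau(\FF)$ is finite when $K_\FF$ is big, and the second assertion of Theorem~\ref{t-acc} follows.

Finally, $R(p,q)\subset H^0(X,pK_X+qK_\FF)$. So the first part of Corollary~\ref{c-bir} follows from Theorem~\ref{t-rel}(2), \eqref{e-mov} and Lemma~\ref{l-crit}. The second part is Lemma~\ref{l-pres}. \qed

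\subsection{Proof of Theorem~\ref{t-bdd}}
Suppose that the theorem fails. Then there is a sequence $(X_i,\FF_i)$ as in the statement such that $i!\,D_i$ is not a very ample Cartier divisor, where $D_i=K_{X_i}+sK_{\FF_i}$. We have $\vol_i(s)=v$, and $R_i(m,ms)=H^0(X_i,mD_i)$ whenever $ms\in\N$. By Theorem~\ref{t-rel}(2) and Lemma~\ref{l-crit}, there is $l$ with $ls\in\N$ such that all the $R_i(l,ls)$ are birational.

We use the construction preceding Proposition~\ref{p-trans}, with $k=\C$, and add one more piece of data. The function $\sigma_0\in R_i(l,ls)$, taken with respect to the bases $\partial$ and $\xi$, has bounded degree. Indeed, by \eqref{e-eff} its polar divisor is at most
\[
l\big(K_Y+(n+1)H\big)+ls\big(K_{\FF,Y}+(r+1)H\big).
\]
The number $K_Y\cdot H^{n-1}$ is bounded, since a general curve section is birational to a plane curve of bounded degree. The divisor $K_{\FF,Y}-K_Y$ is at most the polar divisor of the conormal form $\bigwedge_{b>r}(du_b-\sum_ac_{ab}du_a)$, which has bounded degree too.

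By Lemma~\ref{l-pres} we may therefore include the coefficients of $\sigma_0$ in $\mathbf a_i$, so that $\sigma_0\in\BB$. Then \eqref{e-reg} gives
\begin{equation}\label{e-reg2}
\phi_i(\sigma_0^{w_0}\widetilde\WW_w)\subset R_i(lw_0+w_1,\,lsw_0+w_2).
\end{equation}
Let $B$ be the Zariski closure of the $\mathbf a_i$. By \eqref{e-gen} it is irreducible, and each dense open subset contains almost all $\mathbf a_i$.

For a finite-dimensional space $U\ne0$ of rational functions and an integer $M>0$, let $\Adj_M(U)$ be the space of functions $g$ such that
\[
\ord_\Gamma g+\mult_\Gamma K_Y+1>\tfrac1M\min_{u\in U}\ord_\Gamma u
\]
for every prime divisor $\Gamma$ on every model $Y$. If the moving part $\mathscr M$ of $U$ has simple normal crossings on $Y$, this space is $H^0(Y,K_Y+\lceil\mathscr M/M\rceil)$.

\begin{claim}\label{c-adj}
There are integers $m,M>0$ and $b_1,\dots,b_\nu\in\BB$ with the following properties, where $U_i$ denotes the span of the $\phi_i(b_j)$.
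\begin{enumerate}
\item If $U_i\neq0$, then $\Adj_M(U_i)\subset H^0(X_i,mD_i)$.
\item $U_1$ is birational, $mD_1$ is very ample, and $\Adj_M(U_1)=H^0(X_1,mD_1)$.
\end{enumerate}
\end{claim}

\begin{proof}
We drop the index $1$. Choose $m$ so that $mD$ is very ample, $ms\in\N$, and $D_*=K_X+s_*K_\FF$ is ample and canonical, where $s_*=ms/(m-1)$. Note that
\[
mD=K_X+(m-1)D_*.
\]

Apply Lemma~\ref{l-avg} with the parameter $s_*$, starting from a resolution of $X$. Choose an effective Cartier divisor $G$ on $X$ with $N_0\ge D_*-G$. Since $D_{Y_j}(s_*)\ge D_*$ for all $j$, we get $N_J\ge D_*-\eta G$. Fix $J$ so large that $D_*-\eta G$ is ample and $(X,(m-1)\eta G)$ is klt. Let $(Z,E)=(Y_{J+1},E_J)$.

Choose a small effective $\Q$-divisor $\Delta$ on $Z$, with support containing that of $E$, such that $P=D_*-\eta G-\Delta$ is ample. Then $P\le K_Z+s'E$ for all $s'$ near $s_*$, and the sub-pair
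\[
\big(Z,\ mD-K_Z-(m-1)P\big)
\]
is klt.

Let $L$ and $l_0$ be given by Proposition~\ref{p-flow} for $\phi_1(\widetilde\WW)$ and $(Z,E)$. For a small rational $\theta>0$ define $t$ and $s'$ by
\[
\theta l_0l+t=m-1,\qquad \theta l_0ls+s't=ms,
\]
and put $Q=\theta L+tP-\theta l_0\dv(\sigma_0)$. As $\theta\to0$ we have $s'\to s_*$ and $Q\to(m-1)P$. Fix $\theta$ such that $P\le K_Z+s'E$ and $(Z,mD-K_Z-Q)$ is a klt sub-pair.

For sufficiently divisible $M$, the divisor $MQ$ is very ample. By Proposition~\ref{p-flow}, a basis of $H^0(Z,MQ)$ lifts to elements $b_j\in\sigma_0^{w_0}\widetilde\WW_w$, where $w=M(\theta l_0,t,s't)$. By \eqref{e-reg2}, $U_i\subset R_i(M(m-1),Mms)$. This gives (1), because $(m-1)K_Y+msK_{\FF_i,Y}$ is an integral divisor. The moving part of $U_1$ is $MQ$. So the klt condition says that every section of $mD$ lies in $\Adj_M(U_1)$, which gives (2).
\end{proof}

Over a dense open subset $B^\circ\subset B$ we can resolve the hypersurfaces and the spaces $U_{\mathbf a}$ simultaneously. After shrinking $B^\circ$, the spaces $\Adj_M(U_{\mathbf a})$ form a vector bundle. We may also assume that the images $X'_{\mathbf a}$ of the maps they define form a flat family, and that their normalizations do too.

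\begin{claim}\label{c-im}
For $\mathbf a\in B^\circ$, the variety $X'_{\mathbf a}$ has dimension $n$ and degree at least $m^nv$.
\end{claim}

\begin{proof}
Choose a smooth affine curve $C\to B$ that meets $B^\circ$ and has a point $o$ mapping to $\mathbf a_1$. Let $\mathscr Y\to C$ be a projective resolution of the family of hypersurfaces over $C$. Let $Z'$ be the strict transform of the hypersurface over $o$; it has multiplicity one in its fiber. We may assume that the $b_j$ generate $\OO_{\mathscr Y}(\mathscr M)$, for a divisor $\mathscr M$ such that $\mathscr M\cup Z'$ has simple normal crossings.

The divisor $\mathscr M$ does not contain $Z'$, it restricts to the moving part of $U_1$, and it is nef and big over $C$. By relative Kawamata--Viehweg vanishing, the residue map
\[
H^0\big(\mathscr Y,K_{\mathscr Y}+Z'+\lceil\mathscr M/M\rceil\big)\longrightarrow H^0\big(Z',K_{Z'}+\lceil\mathscr M|_{Z'}/M\rceil\big)=H^0(X_1,mD_1)
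\]
is surjective. Lift a basis. On a general fiber, lying over $\mathbf a\in B^\circ$, the lifts restrict to elements of $\Adj_M(U_{\mathbf a})$. Polynomial relations among the lifts on the generic fiber specialize to $Z'$. So for a very general point of $C$, the Hilbert function of $X'_{\mathbf a}$ is at least that of $X_1$ embedded by $mD_1$. The claim follows by flatness over $B^\circ$.
\end{proof}

For almost all $i$ we have $\mathbf a_i\in B^\circ$. By Claims~\ref{c-adj}(1) and \ref{c-im}, $\Adj_M(U_i)$ is a subspace of $H^0(X_i,mD_i)$ whose image has degree at least $(mD_i)^n$. So it is birational, and its moving part has the same volume as $mD_i$. Subtracting a non-zero effective divisor from a nef and big divisor lowers the volume strictly \cite[Theorem~A]{FKL16}. Hence the moving part is $mD_i$ itself.

Thus $mD_i$ is Cartier and base point free, and it is the pull-back of $\OO(1)$ under a finite birational morphism $X_i\to X'_{\mathbf a_i}$. So $X_i$ is the normalization of $X'_{\mathbf a_i}$. A fixed multiple of $\OO(1)$ is very ample on all these normalizations. Therefore $i!\,D_i$ is very ample for large $i$, contrary to the choice of the sequence. \qed

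\subsection{Proof of Theorem~\ref{t-slope}}
Under either hypothesis we have
\begin{equation}\label{e-up}
\vol(X,\FF,s)\le\vol(K_X+sK_\FF)\le(c+s)^n\vol(K_\FF).
\end{equation}
This is clear if $cK_\FF-K_X$ is pseudo-effective. If $K_\FF$ is nef, it follows from the Khovanskii--Teissier inequality $\vol(\Lambda)\,(K_\FF^n)^{n-1}\le(\Lambda\cdot K_\FF^{n-1})^n$ for big $\Lambda$.

Suppose that $w_i=\vol(K_{\FF_i})$ is strictly decreasing. The numbers $\vol_i(s_0)$ are positive by Theorem~\ref{t-acc} and bounded by \eqref{e-up}. By Theorem~\ref{t-rel}(2), the integers $\ell_i$ for the parameter $s_0$ are bounded. So we may pass to a subsequence as in Proposition~\ref{p-trans}, with $s_i=s_0$. This one subsequence serves for every $s\ge s_0$. Taking $s_i'=s$ and using \eqref{e-up}, we get
\[
(c+s)^n\lim w_i\ge\liminf\vol_i(s)\ge\vol_1(s).
\]
Divide by $s^n$ and let $s\to\infty$. By \eqref{e-lim} we obtain $\lim w_i\ge w_1$, which is impossible. \qed

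\begin{thebibliography}{BDPP13}

\bibitem[Ale94]{Ale94} V.~Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. \textbf{5} (1994).

\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u aun, and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[CP19]{CP19} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019).

\bibitem[CLSS26]{CLSS26} P.~Cascini, J.~Liu, C.~Spicer, and R.~Svaldi, \emph{Birational boundedness of stable families}, preprint, 2026.

\bibitem[CZ26]{CZ26} Y.-A.~Chen and M.~Zhu, \emph{Boundedness of polarized foliated surfaces}, arXiv:2607.28586.

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle, and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

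\bibitem[Fan25]{Fan25} Z.~Fan, \emph{Volumes of foliations birationally bounded by algebraically integrable families}, preprint, 2025.

\bibitem[FKL16]{FKL16} M.~Fulger, J.~Koll\'ar, and B.~Lehmann, \emph{Volume and Hilbert function of $\R$-divisors}, Michigan Math. J. \textbf{65} (2016).

\bibitem[HK16]{HK16} C.~D.~Hacon and S.~J.~Kov\'acs, \emph{On the boundedness of slc surfaces of general type}, arXiv preprint, 2016.

\bibitem[HL21]{HL21} C.~D.~Hacon and A.~Langer, \emph{On birational boundedness of foliated surfaces}, J. Reine Angew. Math. \textbf{770} (2021).

\bibitem[HM06]{HM06} C.~D.~Hacon and J.~McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. \textbf{166} (2006).

\bibitem[HMX13]{HMX13} C.~D.~Hacon, J.~McKernan, and C.~Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. \textbf{177} (2013).

\bibitem[HJLL]{HJLL} J.~Han, J.~Jiao, M.~Li, and J.~Liu, \emph{Volume of algebraically integrable foliations and locally stable families}, preprint.

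\bibitem[HwK03]{HwK03} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003).

\bibitem[Kol73]{Kol73} E.~R.~Kolchin, \emph{Differential algebra and algebraic groups}, Academic Press, 1973.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LM09]{LM09} R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[L\"u25]{Lu25} X.~L\"u, \emph{Unboundedness of foliated varieties}, 2025.

\bibitem[P\u au07]{Pau07} M.~P\u aun, \emph{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. \textbf{76} (2007).

\bibitem[PS19]{PS19} J.~V.~Pereira and R.~Svaldi, \emph{Effective algebraic integration in bounded genus}, Algebr. Geom. \textbf{6} (2019).

\bibitem[Siu98]{Siu98} Y.-T.~Siu, \emph{Invariance of plurigenera}, Invent. Math. \textbf{134} (1998).

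\bibitem[SS23]{SS23} C.~Spicer and R.~Svaldi, \emph{Effective generation for foliated surfaces: results and applications}, J. Reine Angew. Math. \textbf{795} (2023).

\bibitem[Tak06]{Tak06} S.~Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. \textbf{165} (2006).

\bibitem[Tsu06]{Tsu06} H.~Tsuji, \emph{Pluricanonical systems of projective varieties of general type I}, Osaka J. Math. \textbf{43} (2006).

\bibitem[Vie83]{Vie83} E.~Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. \textbf{1} (1983).

\end{thebibliography}

\end{document}
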